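# UNIFORM VARIATION OF HIGHER RANK UNIT ROOT L-FUNCTIONS

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

In this paper, we determine when the unit root L-functions of an overconvergent F-isocrystal and of its pull-backs have uniformly bounded slope parts as the weight varies. This is the higher rank form of the Gouvêa–Mazur problem, posed by Wan [22, Questions 8.3 and 8.4] in his proof of Dwork's conjecture. The answer depends only on the monodromy group.

Let $X$ be a smooth geometrically connected variety over a finite field $\mathbf F_q$ of characteristic $p$. Let $\phi$ be an overconvergent F-isocrystal on $X$. We assume throughout that at every point the slopes of $\phi$ are non-negative and exactly $r\ge1$ of them are zero. The unit root part $\phi_0$ corresponds to a $p$-adic representation of $\pi_1(X)$ of rank $r$. Let $\Pi$ be the image of the geometric fundamental group. For $k\geq1$, put
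$$L(\phi_0^k,T)=\prod_{x}\det(I-\phi_{0,x}^k\,T^{\deg x})^{-1},$$
where $x$ runs over the closed points and $\phi_{0,x}$ is the linear Frobenius map of the fibre. Dwork [8] conjectured, and Wan [21][22][23] proved, that this function is $p$-adic meromorphic. Among its reciprocal zeros and poles of valuation $s$, let $d_s(k)$ be the number of zeros minus the number of poles, and let $D_s(k)$ be their sum.

A *pull-back* of $\phi$ is its inverse image on a smooth geometrically connected variety $Y$ mapping to $X$, defined over a finite extension of $\mathbf F_q$. Our main result is the following.

**Theorem 1.1.** *The following conditions are equivalent.*

(a) *The group $\Pi$ has an open solvable subgroup.*

(b) *For every pull-back of $\phi$, twisted by any character of finite order, and for every $s$, the total degree $D_s(k)$ is bounded in $k$.*

(c) *The same holds for the difference degree $d_s(k)$.*

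*If the Frobenius polynomials of $\phi$ have coefficients in $\mathbf Q_p$, the characters may be omitted from* (b) *and* (c).

The problem comes from modular forms. For the universal ordinary elliptic curve, $L(\phi_0^k,T)$ is a quotient of two characteristic series of $U_p$. Their variation with $k$ is the subject of the Gouvêa–Mazur conjecture [10] and of Coleman's theory [4]. Wan [23] proved boundedness for every $\phi$ with $r=1$, and Grosse-Klönne [11] interpolated these L-functions over weight space. For $r>1$, Wan showed that $d_0(k)$ is bounded. He expected $D_s(k)$ to be unbounded in general but had no example, and he was less sure about $d_s(k)$, especially for $r=2$. We show that both questions have a negative answer in Dwork's original geometric setting, in every rank $r\geq 2$, and we find the largest possible order of growth.

**Corollary 1.2.** *For every prime $p$ and every $g\geq2$, there are a family of ordinary abelian varieties of dimension $g$ over a smooth variety over a finite field of characteristic $p$, and a rational number $s$, such that the unit root L-functions of its first crystalline cohomology satisfy*
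$$0<\limsup_{k\to\infty}\frac{|d_s(k)|}{k^{g-1}}\le\limsup_{k\to\infty}\frac{D_s(k)}{k^{g-1}}<\infty .$$

Our proof of unboundedness needs the change of base. We do not decide the question for a prescribed base, such as the ordinary locus of the Siegel modular variety itself.

The proof is organized as follows. Section 2 fixes the normal forms and trace formulas. Section 3 proves a general upper bound.

**Theorem 1.3.** *For every $\phi$ and every $s$, we have $D_s(k)=O(k^{r-1})$.*

Section 4 treats the solvable case. It reduces to rank one by Artin induction and a theorem of D'Addezio [6].

Sections 5 and 6 contain the main new step, a universality theorem for Kummer twists. For a regular function $a$ on $X\otimes\mathbf F_Q$, let $\chi_a$ be the Kummer character of the open set $a\neq0$. Its value at a point $y$ is the Teichmüller lifting of the norm of $a(y)$ to $\mathbf F_Q$. The letter $S$ will denote any functor of the form $\mathrm{Sym}^i\otimes\wedge^j$. Let $V$ be a stable lattice in the representation attached to $\phi_0$, let $W=W(\mathbf F_q)$, and let $v$ be the valuation with $v(p)=1$. The hypothesis "normalized" below is defined in section 2. It holds on a finite étale cover of a dense open set.

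**Theorem 1.4** (universality). *Let $(X,\phi,V)$ be normalized, with $n=\dim X\ge1$. Let $\alpha$ be an $h\times h$ matrix over the group ring $W[\Pi]$, and let $\alpha_S$ be its matrix on $S(V)^h$. For every $N\geq1$ there are a power $Q$ of $q$ and a function $a$ such that, for all $S$ simultaneously,*
$$L(S(\phi_0)\otimes\chi_a,T)^{(-1)^{n-1}}=U_S(T)\det(I-T\Theta_S).$$
*Here $U_S$ is analytic without zeros on $v(T)\ge-N$, and $\Theta_S$ is an infinite matrix with integral entries satisfying*
$$\Theta_S\equiv\begin{pmatrix}\alpha_S&0\\0&0\end{pmatrix}\pmod{p^N}.$$

This is a $p$-adic and non-commutative counterpart of Voronin universality, see [1] for the archimedean theorem over function fields. As in Boyarsky [3], we regard a Kummer character as a product of many Frobenius steps. The point is that these steps can be chosen to realize any element of the group ring, and that one choice works for infinitely many $S$.

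In section 7, we choose $\alpha$ using the representation theory of Frobenius kernels.

**Theorem 1.5.** *Assume that $\Pi$ has no open solvable subgroup. Then there are a pull-back of $\phi$ to an étale $X$-scheme, a Kummer twist of it, and integers $s\ge0$ and $m\ge1$, such that $d_s(k)$ is a polynomial in $k$ of degree $e\geq1$ for all $k\equiv1\pmod m$. If $\Pi$ contains an open subgroup of $\mathrm{SL}_r(\mathbf Z_p)$, we can take $e=r-1$.*

Section 8 removes the character by means of Gauss sums and completes the proof.

## 2. $\sigma$-modules and trace formulas

Our F-isocrystals are taken with respect to the $q$-th power Frobenius. They have coefficients in a finite extension $K$ of $W[1/p]$, which we enlarge when convenient. Let $R$ be its ring of integers and $\pi$ a uniformizer. We use the equivalence between unit root F-isocrystals and representations of $\pi_1(X)$, see [5].

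Put $S_{k,i}=\mathrm{Sym}^{k-i}\otimes\wedge^i$, understood to be zero if $i>k$. Newton's identity gives the decomposition formula used in [21]:
$$L(\phi_0^k\otimes\chi,T)=\prod_{i=1}^{r}L(S_{k,i}(\phi_0)\otimes\chi,T)^{(-1)^{i-1}i}.\tag{2.1}$$

Suppose that $X$ is finite étale over $\mathbf A^n$. Its coordinate ring lifts to a finite étale algebra $A$ over $W[x]^\dagger=W[x_1,\dots,x_n]^\dagger$. The map $\sigma(x_i)=x_i^q$ extends uniquely to a Frobenius lifting on $A$, and then $R$-linearly to $A_R=A\otimes_WR$. The next lemma is a variant of [22, Lemma 7.4].

**Lemma 2.1.** *After shrinking $X$ and enlarging $K$, the variety $X$ is finite étale over $\mathbf A^n$, and $\phi$ is given by a free $\sigma$-module $M$ over $A_R$ with matrix*
$$G\equiv\begin{pmatrix}G_0&0\\0&0\end{pmatrix}\pmod\pi,\qquad G_0\in\mathrm{GL}_r(A_R).$$
*The unit root part $M_0$ of the completion of $M$ corresponds to the given lattice $V$. If $\pi_1(X)$ acts trivially on $V/\pi V$, we can take $G_0=I$.*

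*Proof.* Shrink $X$ so that the Newton polygon is constant. The underlying convergent F-isocrystal then has a slope filtration, by [13] and [15, Corollary 4.2]. After enlarging $K$, each graded piece other than $\phi_0$ is a unit root object multiplied by a scalar of positive valuation. Choose a stable lattice in each of the resulting representations, the first being $V$. Modulo $\pi$, these lattices define vector bundles. Shrink $X$ until these are free, and once more so that $X$ is finite étale over $\mathbf A^n$ [14, Theorem 2].

The lattices now give free $\sigma$-modules over the completion $\hat A_R$. Lift their bases and multiply the successive lifts by increasing powers of $\pi$. This gives a convergent basis whose matrix has the required form. Overconvergent sections are dense, and $A_R\to\hat A_R$ is faithfully flat. Thus, a close approximation to this basis is a basis of the overconvergent module, and it spans the same $\hat A_R$-lattice. If $V/\pi V$ is trivial, we start from a basis of $M_0$ which is fixed modulo $\pi$. $\square$

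We call $(X,\phi,V)$ **normalized** if the conclusion holds with $G_0=I$. This property is preserved by extension of the constant field.

We shall need series $\sum c_zx^z$ with exponents $z\in\mathbf Z[1/p]_{\geq0}^n$ and coefficients $c_z\in R$ tending to zero. Write $|z|=z_1+\dots+z_n$. For rational $\varepsilon>0$ and $c\geq0$, let $\mathcal L(\varepsilon,c)$ consist of the series, or matrices of series, with
$$v(c_z)\geq\varepsilon(|z|-c).$$
Then $\mathcal L(\varepsilon,c)\mathcal L(\varepsilon,c')\subset\mathcal L(\varepsilon,c+c')$. Every element of $R[x]^\dagger$ lies in some $\mathcal L(\varepsilon,c)$. Every element of $R+\pi R[x]^\dagger$ lies in the ring $\mathcal L(\varepsilon,0)$ for small $\varepsilon$.

Let $E$ be a finite projective $\sigma$-module over $A$, for instance $E=A$. It is free over $W[x]^\dagger$, by the Quillen–Suslin theorem applied modulo $p$. Fix a basis. Let $G_E$ be the Frobenius matrix, and let $\mathrm{reg}(a)$ be the matrix of multiplication by $a$. If a free $\sigma$-module over $A_R$ has matrix $H$, then its tensor product with $E$ has matrix $\mathrm{reg}(H)(I\otimes G_E)$ over $R[x]^\dagger$.

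In the normalized case, the entries of $S(G)$ are integral polynomials in finitely many elements of $R+\pi A_R$. Hence
$$G_S:=\mathrm{reg}(S(G))(I\otimes G_A)\in\mathcal L(\varepsilon,c),\quad\text{with $\varepsilon,c$ independent of $S$.}\tag{2.2}$$

Given a matrix $F=\sum F_zx^z$ and a power $Q$ of $q$, its *Dwork matrix* $\Theta$ has the block $F_{Qu'-u}$ in position $(u,u')$. We define $\mathrm{Tr}\,\Theta^m$ by summing over closed paths of length $m$, and we put
$$\det(I-T\Theta)=\exp\Big(-\sum_m\mathrm{Tr}\,\Theta^m\,\frac{T^m}m\Big).$$
In our applications the path sums converge unconditionally. The determinant is therefore the coefficientwise limit of the determinants of finite principal submatrices. It is unchanged under conjugation by a diagonal matrix, and under a change of basis in a finite block. The first part of the next lemma is Dwork's trace formula [7].

**Lemma 2.2.** *Put $F_{(m)}(x)=F(x)F(x^Q)\cdots F(x^{Q^{m-1}})$.*

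(i) *If $F$ has integer exponents and $u,u'$ run over $\mathbf Z_{\geq0}^n$, then*
$$(Q^m-1)^n\,\mathrm{Tr}\,\Theta^m=\sum_{x_i^{Q^m-1}=1}\mathrm{Tr}\,F_{(m)}(x).$$

(ii) *If $F$ has finite size and $u,u'$ run over $\mathbf Z[1/p]_{>0}^n$, then*
$$(-1)^n\,\mathrm{Tr}\,\Theta^m\equiv\sum_{x_i^{Q^m}=x_i}\mathrm{Tr}\,F_{(m)}(x)\pmod{Q^m}.$$

*Proof.* A closed path $u_0,\dots,u_m=u_0$ is the same as a sequence of exponents $z^{(i)}=Qu_i-u_{i-1}$ with $\sum Q^{i-1}z^{(i)}=(Q^m-1)u_0$. Thus $\mathrm{Tr}\,\Theta^m$ is the sum over $u$ of the coefficients of $x^{(Q^m-1)u}$ in $\mathrm{Tr}\,F_{(m)}$. This gives (i). In one variable, the sum of $x^z$ over the solutions of $x^{Q^m}=x$ is $Q^m-1$ if $z\in(Q^m-1)\mathbf Z[1/p]_{>0}$. Otherwise it is $0$ or $Q^m$. This gives (ii). $\square$

## 3. A uniform bound

In this section, $X$ need not be geometrically connected. The rank of $S_{k,i}(\phi_0)$ is $O(k^{r-1})$. By (2.1), Theorem 1.3 follows from the next result.

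**Proposition 3.1.** *For every $s$ there is a constant $C$ such that, for all $S$, the function $L(S(\phi_0),T)$ has at most $C\cdot\mathrm{rank}\,S(\phi_0)$ reciprocal zeros and poles of valuation at most $s$.*

We locate the unit root subspace by a fixed point formula, in the manner of Ruelle [16]. For $r=1$, the resulting module is Wan's limiting module [23].

*Proof.* We use induction on $\dim X$, the case of dimension zero being clear. We may then shrink $X$. Assume that $X$ is as in Lemma 2.1. It suffices to treat the open set $X^\circ$ lying over $\mathbf G_m^n$.

Write $G$ in blocks $G_{00},G_{01},G_{10},G_{11}$, with $G_{00}$ of size $r$. Let $y$ be a matrix of variables of the shape of $G_{10}$, and put
$$J=G_{00}+G_{01}y,\qquad\tau=(G_{10}+G_{11}y)J^{-1},\qquad\text{so that}\quad G\binom Iy=\binom I\tau J.$$
Let $H_i$ be the infinite matrix over $A_R$ of the map $\eta\mapsto\tau^*\eta\cdot S(J)$ on row vectors of $i$-forms in $y$, in the monomial basis. Products of such matrices correspond to products of the matrices $G$.

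Let $x\in X(\mathbf F_{q^m})$. The product of the values of $H_i$ along the Frobenius orbit of its Teichmüller lifting is the operator attached to the Frobenius matrix of the fibre. The corresponding map $\tau$ is a contraction of the unit polydisc. Its fixed point is the unit root subspace, and the value of $J$ there is $\phi_{0,x}$. Let $\mathfrak n_x$ be the derivative of $\tau$ at this point. In coordinates centred at the fixed point, the operator is block triangular for the degree in $y$. Its trace is therefore
$$t_i(x)=\mathrm{Tr}\,S(\phi_{0,x})\,\frac{\mathrm{Tr}\wedge^i\mathfrak n_x}{\det(I-\mathfrak n_x)}.$$
This does not depend on the basis of $M$, and $\sum(-1)^it_i(x)=\mathrm{Tr}\,S(\phi_{0,x})$.

Let $E$ be a finite projective $\sigma$-module over $A$. Consider the series in $y$ over $A_R$ such that, after applying $\mathrm{reg}$, the coefficient of $x^zy^\beta$ has valuation at least $\varepsilon(|z|+|\beta|)$. They form a ring which is stable under differentiation in $y$. For small $\varepsilon$, it contains the entries of $\tau$ and of $G_{00}^{-1}J$, because the other three blocks of $G$ are divisible by $\pi$.

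It follows that in a column of $\mathrm{reg}(H_i)(I\otimes G_E)$ indexed by $y^\beta$, the coefficient of $x^z$ has valuation at least $\varepsilon(|z|+|\beta|-c)$, for suitable $\varepsilon$ and $c$. Form the Dwork matrix as in Lemma 2.2(i), with $Q=q$, and multiply its $(u,u')$ block by $p^{\varepsilon(|u|-|u'|)}$. The columns indexed by $(u',\beta)$ then have valuation at least
$$\varepsilon(|u'|+|\beta|-c).\tag{3.1}$$
Thus its determinant $C_i(E,T)$ is entire. Lemma 2.2(i) gives
$$\log C_i(E,T)=-\sum_m\frac{T^m}{m(q^m-1)^n}\sum_{x\in X^\circ(\mathbf F_{q^m})}\mathrm{Tr}(\mathrm{Frob}_x\mid E)\,t_i(x).\tag{3.2}$$
Hence the L-function of $S(\phi_0)$ on $X^\circ$ is a product of the functions $C_i(A,q^jT)^{\pm\binom nj}$. It remains to bound the number of zeros of $C_i(A,T)$.

Let $X'\to X$ be a finite étale cover trivializing $V/\pi V$, with lifting $A'$. By (3.2),
$$C_i(A',T)=C_i(A,T)\,C_i(A'/A,T).$$
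The left side is the function attached to $X'$, and both factors on the right are entire. We may therefore replace $X$ by $X'$ and assume $G_0=I$.

Now $J$ itself has entries in the above ring. Thus $\varepsilon$ and $c$ in (3.1) are independent of $S$. The number of reciprocal zeros of valuation at most $s$ is bounded by $\log_p$ of the norm of $C_i(A,T)$ on $|T|=p^{s+1}$. By (3.1), this is at most the sum over all columns of
$$\max\{0,\ s+1-\varepsilon(|u'|+|\beta|-c)\}.$$
The sum is a constant times $\mathrm{rank}\,S(\phi_0)$. $\square$

## 4. The solvable case

We use the following theorem of D'Addezio [6, Theorem 1.2.2]. Let $\mathcal N$ be a convergent subobject of an overconvergent F-isocrystal with constant slopes on a smooth variety. Then the smallest overconvergent subobject containing $\mathcal N$ has the same minimal slope part as $\mathcal N$.

This smallest subobject is stable under $K$ if $\mathcal N$ is. Consequently, the minimal slope part of an irreducible overconvergent F-isocrystal with constant slopes is irreducible.

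Let $\rho$ be the representation attached to $\phi_0$. The quotient $\rho(\pi_1(X))/\Pi$ is abelian. Thus condition (a) of Theorem 1.1 says that $\rho(\pi_1(X))$ has a solvable Lie algebra. This property passes to pull-backs and to twists of finite order. The implication (a)$\Rightarrow$(b) therefore follows from the next result.

**Proposition 4.1.** *Let $X$ be smooth and connected. If $\rho(\pi_1(X))$ has a solvable Lie algebra, then $D_s(k)$ is bounded for every $s$.*

*Proof.* By induction on the dimension, we may assume that $\phi$ has constant slopes. After enlarging $K$, the representation $\rho$ is triangular on an open normal subgroup, with finite quotient $\Gamma$. For a cyclic subgroup $C\subset\Gamma$, let $X_C$ be the corresponding cover. Let $\theta_C$ be the function on $C$ equal to $|C|$ on generators and to zero elsewhere. We have [18, §9.4]
$$\sum_C\mathrm{Ind}_C^\Gamma\theta_C=|\Gamma|.\tag{4.1}$$
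The same identity for cyclic groups shows that $\theta_C$ is an integral combination of the characters $\mathrm{Ind}_{C'}^C1$, with $C'\subset C$.

Enlarge $K$ so that the irreducible constituents of $\phi$ on each $X_C$ are absolutely irreducible. Let $\psi$ be such a constituent, with unit root representation $\rho_1$ of rank $t>0$. By D'Addezio's theorem, $\rho_1$ is absolutely irreducible. Since $C$ is cyclic, Clifford theory shows that $\rho_1$ restricts on the normal subgroup to a sum of $t$ distinct characters. An element $g$ mapping to a generator of $C$ permutes their lines cyclically. Hence
$$\mathrm{Tr}\,\rho_1(g^k)=\begin{cases}t\big((-1)^{t-1}\det\rho_1(g)\big)^{k/t},&t\mid k,\\0,&t\nmid k.\end{cases}$$
The character $\det\rho_1$ is the rank one unit root part of the overconvergent F-isocrystal $\wedge^t\psi$.

Multiply (4.1) by the class function $\mathrm{Tr}\,\rho(g^k)$ and pass to L-functions. We find that $L(\phi_0^k,T)^{|\Gamma|}$ is a product of L-functions of the characters $(\det\rho_1)^{k/t}$ on the covers $X_{C'}$. The number of factors and their integer exponents are bounded independently of $k$. Theorem 1.3 with $r=1$ applies to each factor. $\square$

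## 5. Cartier operators

In this section, we realize any matrix over a finite group ring by Cartier operators. Assume that $q\geq5$ and that $X$ is finite étale over $\mathbf A^n$, with $n\geq1$. Let $\tilde X\to X$ be a finite étale Galois cover with group $\Gamma$, such that $\tilde X$ is geometrically connected.

Fix $\nu\ge1$. Let $H$ be the finite étale algebra over $A/p^\nu$ lifting the coordinate ring $B$ of $\tilde X$. It is a projective module over $\Lambda=(W/p^\nu)[\Gamma]$. Every element of $H$ is uniquely of the form $\sum\sigma(b_u)x^u$ with $0\le u_i<q$. The Cartier operator $\kappa$ sends it to $b_{(q-1,\dots,q-1)}$. It commutes with $\Gamma$ and with trace maps, and $\kappa(\sigma(b)b')=b\,\kappa(b')$.

The first lemma is an equivariant form of a standard splitting argument, compare [20].

**Lemma 5.1.** *Let $P\subset B$ be a finite projective $\mathbf F_q[\Gamma]$-submodule, and let $\beta:P\to B$ be $\mathbf F_q[\Gamma]$-linear. For every large $l$, there is $a\in B^\Gamma$ such that $\beta=\kappa^l\circ a$ on $P$.*

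*Proof.* Let $b_1,\dots,b_m$ be a basis of $P$ over $\mathbf F_q$. Let $B_l$ denote $B$ as a module over itself through the $q^l$-th power map. It is free, and its geometric fibres are the quotients of $B\otimes\bar{\mathbf F}_q$ by the Frobenius powers $\mathfrak m^{[q^l]}$ of maximal ideals.

The ring $B\otimes\bar{\mathbf F}_q$ is a domain. For each $\mathfrak m$, the $b_i$ are therefore independent modulo $\mathfrak m^{[q^l]}$ when $l$ is large. The set of $\mathfrak m$ where they are independent is open and grows with $l$. Hence it is everything for large $l$, and the $b_i$ form a basis of a direct summand of $B_l$.

Every $B$-linear map $B_l\to B$ has the form $\kappa^l\circ b$. It follows that every $\mathbf F_q$-linear map $P\to B$ has this form. Since $P$ is projective, $\beta=\sum_\gamma\gamma\beta_0\gamma^{-1}$ for some $\mathbf F_q$-linear map $\beta_0=\kappa^l\circ b$. Take $a=\sum_\gamma\gamma(b)$. $\square$

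Teichmüller lifting is not additive, so Lemma 5.1 does not lift directly modulo $p^\nu$. We use multiplication instead. The next lemma is a monoid version of Serre's lifting lemma [17, IV.3.4].

**Lemma 5.2.** *Let $P$ be a finite projective $\Lambda$-module. Suppose that $P/pP=\bar P_1\oplus\bar P_2$, where $\bar P_1$ is isomorphic to a direct summand of $\bar P_2$. Let $\mathcal M$ be a multiplicatively closed subset of $E=\mathrm{End}_\Lambda(P)$ which maps onto $E/pE$. Then the decomposition lifts to $P=P_1\oplus P_2$ in such a way that $\mathcal M\supset\mathrm{End}_\Lambda(P_1)\oplus0$.*

*Proof.* The set $U=\mathcal M\cap E^\times$ is a finite group mapping onto $(E/pE)^\times$. Let $\zeta\in W$ be a root of unity of order $q-1$. Lift $\mathrm{diag}(\zeta,1)$ to an element $\tau\in U$ of order $q-1$. Its eigenspaces give the decomposition $P=P_1\oplus P_2$. Write
$$E=E_+\oplus E_0\oplus E_-,\qquad E_+=\mathrm{Hom}(P_2,P_1),\quad E_-=\mathrm{Hom}(P_1,P_2).$$
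Conjugation by $\tau$ acts on the three summands by $\zeta,1,\zeta^{-1}$.

We claim that $1+E_+\subset U$. Let $U_+$ be a minimal $\tau$-stable subgroup of $U$ with image $1+E_+/pE_+$. It is a $p$-group. By Maschke's theorem and minimality, its Frattini quotient is $E_+/pE_+$. Since $q\geq5$, the reduction of $\zeta$ is not Galois conjugate to $1$ or to its own inverse. Thus $U_+$ has no non-zero equivariant homomorphism to an $\mathbf F_q$-vector space on which $\tau$ acts by $1$ or by $\zeta^{-1}$.

Suppose that $U_+\subset1+E_++p^jE$, which is true for $j=1$. The $E_-$ component defines an equivariant homomorphism to $p^jE_-/p^{j+1}E_-$, so it vanishes there. The $E_0$ component then defines an equivariant homomorphism to $p^jE_0/p^{j+1}E_0$, which also vanishes. By induction, $U_+\subset1+E_+$. An additive subgroup of $E_+$ mapping onto $E_+/pE_+$ is all of $E_+$. This proves the claim. In the same way, $1+E_-\subset U$.

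Let $e_1$ be the projection onto $P_1$. A suitable power of a lift of $e_1$ to $\mathcal M$ is an idempotent $e_1'\equiv e_1\pmod p$. We have $e_1'=ue_1u^{-1}$ with $u\in1+pE$. Factor $u=u_+u_-u_0$ with $u_\pm\in1+E_\pm$ and $u_0\in E_0$. Then
$$e_1=(u_+u_-)^{-1}e_1'\,u_+u_-\in\mathcal M.$$
Finally, $\mathcal M$ contains $e_1(1+\beta)(1+\gamma)e_1=e_1+\beta\gamma$ for all $\beta\in E_+$ and $\gamma\in E_-$. By projectivity, $P_1$ is a direct summand of $P_2$. Thus $\beta\gamma$ is an arbitrary endomorphism of $P_1$. $\square$

A *word* is a pair $w=(l,a)$ with $l\geq\nu$ and $a\in B^\Gamma$. We call $l$ its length. Words are multiplied by the rule
$$(l_2,a_2)(l_1,a_1)=(l_1+l_2,\ a_1a_2^{q^{l_1}}).$$
Choose a lift $\tilde a\in A$ of $a$, and define
$$\Theta_w=\kappa^l\circ\tilde a^{q^\nu}:H\longrightarrow H.$$
This is $\Lambda$-linear and independent of the lift, and $\Theta_{w_2w_1}=\Theta_{w_2}\Theta_{w_1}$.

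In a basis of $H$ over $(W/p^\nu)[x]$, the map $\Theta_w$ takes degree $d$ to degree at most $d/q^l+O(1)$. Hence $H$ is the direct sum of a finite module on which $\Theta_w$ is bijective, called its *stable part*, and a module on which $\Theta_w$ is locally nilpotent. On any finite set, all sufficiently divisible powers of $\Theta_w$ equal the projection to the stable part.

**Proposition 5.3.** *Let $\alpha$ be an $h\times h$ matrix over $\Lambda$. There are words $b,w$ with the following property. The stable part of $\Theta_b$ has the form $P=\Lambda^h\oplus P_2$. If $\mathrm{pr}$ is the projection to $P$, then $\mathrm{pr}\circ\Theta_w$ is right multiplication by $\alpha$ on $\Lambda^h$ and is zero on $P_2$.*

*Proof.* For $w=(l,a)$, put $\theta_w=\kappa^l\circ a$ on $B$. Modulo $p$, we have
$$\Theta_w=(\kappa^{l-\nu}a)\circ\kappa^\nu,\qquad\theta_w=\kappa^\nu\circ(\kappa^{l-\nu}a).\tag{5.1}$$
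By the normal basis theorem, $B$ contains a free $\mathbf F_q[\Gamma]$-module of rank $2h$. By Lemma 5.1, there is a word $b$ such that $\theta_b$ is the identity on this module. The stable part $\bar P$ of $\theta_b$ contains it as a direct summand, since $\mathbf F_q[\Gamma]$ is self-injective. The modules $P$ and $\bar P$ are projective, being direct summands of $H$ and $B$.

By (5.1), the map $\kappa^\nu$ identifies $P/pP$ with $\bar P$. It commutes with the projections and carries $\Theta_w$ to $\theta_w$. Let $\mathcal M$ be the set of maps $\mathrm{pr}\circ\Theta_w$ on $P$, as $w$ varies. It is closed under multiplication, as one sees from the words $w_2b^Lw_1$. It maps onto $\mathrm{End}_\Lambda(P/pP)$, by Lemma 5.1 applied to $\bar P$. Now apply Lemma 5.2. $\square$

## 6. Universality of Kummer twists

We now prove Theorem 1.4. Put $\nu=4N$. Let $\Gamma$ be the image of $\pi_1(X)$ acting on $V/p^\nu V$. After a constant field extension, we may assume that $q\geq5$ and that $\Gamma$ is the image of $\Pi$. Choose words $b,w$ as in Proposition 5.3. The required character will come from the word $b^Lwb^L$ for a suitable $L$.

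Let $A^{\rm perf}$ be the completion of $A\otimes_{W[x]}W[x^{1/p^\infty}]$. The map $\sigma$ is an automorphism of this ring. For a word $w'=(l,a)$, the Teichmüller lifting of $a^{q^\nu}$ is
$$t_{w'}=\lim_{j\to\infty}\sigma^{-j}(\tilde a^{q^{\nu+j}})\in A^{\rm perf}.$$
For an exponent $z$, let $\delta(z)$ be the least $j\geq0$ such that $q^jz$ is integral.

**Lemma 6.1.** *The matrix $\mathrm{reg}(t_{w'})$ lies in some $\mathcal L(\varepsilon,c)$ and is congruent to $\mathrm{reg}(\tilde a^{q^\nu})$ modulo $p^\nu$. For non-integral $z$, its coefficient of $x^z$ has valuation at least $\nu+\delta(z)$.*

*Proof.* Since $\tilde a^q\equiv\sigma(\tilde a)\pmod p$, the difference between the terms $j$ and $j-1$ of the limit lies in $p^{\nu+j}\sigma^{-j}(A)$. Its matrix has exponents in $q^{-j}\mathbf Z^n$. This proves the last two assertions.

Choose $\varepsilon,c$ such that $\mathcal L(\varepsilon,c)$ contains $G_A$, $G_A^{-1}$ and $\mathrm{reg}(\tilde a^{q^\nu})$. The matrix of the $j$-th term is the conjugate of $\sigma^{-j}(\mathrm{reg}(\tilde a^{q^\nu})^{q^j})$ by the product $\sigma^{-j}(G_A)\cdots\sigma^{-1}(G_A)$. Since $\sigma^{-i}\mathcal L(\varepsilon,c)\subset\mathcal L(\varepsilon,c/q^i)$, this matrix lies in $\mathcal L(\varepsilon,3c)$. So does the limit. $\square$

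Put $Q=q^l$. The matrix of $t_{w'}\phi^l$ on $S(M)$ is
$$F_{w'}=\mathrm{reg}(t_{w'})\,G_S\,\sigma(G_S)\cdots\sigma^{l-1}(G_S),$$
and $F_{w_2w_1}=F_{w_1}\sigma^{l_1}(F_{w_2})$. From now on, $w'$ is a product of copies of $b$ and $w$. Let $\Theta$ be the Dwork matrix of $F_{w'}$, as in Lemma 2.2(ii).

**Lemma 6.2.** *There is a number $B_0$, independent of $S$ and $w'$, with the following property. Let $I_0$ be the finite set of integral indices $u$ with $|u|\leq B_0$. After a diagonal conjugation which is trivial on $I_0$, all blocks of $\Theta$ outside $I_0\times I_0$ are divisible by $p^N$.*

*Proof.* By (2.2) and Lemma 6.1, the matrices $F_b$ and $F_w$ lie in some $\mathcal L(\varepsilon,c)$ independent of $S$. An exponent of $F_{w'}$ is a sum $z=\sum q^{s_i}z^{(i)}$ of exponents of the factors, with distinct $s_i<l$. We have $2q^{s_i}\le Q$ and $\sum q^{s_i}\le Q$. The corresponding term therefore has valuation at least
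$$\varepsilon\sum_i\max\{0,|z^{(i)}|-c\}\ \ge\ 2\varepsilon\Big(\frac{|z|}Q-c\Big).$$
Let $v(u,u')\geq0$ be the least valuation in the $(u,u')$ block of $\Theta$. We obtain
$$v(u,u')\geq2\varepsilon\Big(|u'|-\frac{|u|}Q-c\Big).\tag{6.1}$$
Choose $B_0$ with $\varepsilon B_0/2-2\varepsilon c\geq\nu$. Define two weight functions by
$$\omega_1(u)=\begin{cases}0,&|u|\le B_0,\\ \varepsilon|u|,&|u|>B_0,\end{cases}\qquad
\omega_2(u)=\begin{cases}0,&u\text{ integral},\\-\frac12(\nu+\delta(u)),&\text{otherwise}.\end{cases}$$
Put $v_i=v(u,u')+\omega_i(u)-\omega_i(u')$.

If $|u'|\leq B_0$, then $v_1\geq\omega_1(u)$. If $|u'|>B_0$, then (6.1) and $Q\ge4$ give $v_1\geq\varepsilon B_0/2-2\varepsilon c$. Thus $v_1\geq0$ always, and $v_1\geq\nu$ if $|u|$ or $|u'|$ exceeds $B_0$.

If both indices are integral, then $v_2\geq0$. Otherwise we claim that $v_2\geq\nu/2$. This is clear if $u$ is integral. It is also clear if $u$ is non-integral and $\delta(u')\geq\delta(u)+l$, since $l\geq\nu$. In the remaining case, $\delta(Qu'-u)=\delta(u)>0$. The last property in Lemma 6.1 is preserved by products and by $\sigma$, so it holds for $F_{w'}$. Hence $v(u,u')\geq\nu+\delta(u)$, which proves the claim.

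Multiply the $(u,u')$ block by $p^{\omega(u)-\omega(u')}$, where $\omega=(\omega_1+\omega_2)/2$. Its valuation becomes $(v_1+v_2)/2$. This is at least $\nu/4=N$ outside $I_0\times I_0$. $\square$

**Lemma 6.3.** *Let $w'=b^Lwb^L$, where $L$ is sufficiently divisible, independently of $S$. After an integral change of basis, the $I_0\times I_0$ block of $\Theta$ is congruent to $\mathrm{diag}(\alpha_S,0)$ modulo $p^\nu$.*

*Proof.* We work modulo $p^\nu$. A word $(l,a)$ acts on the dual module $S(M)^\vee$ by
$$(\Theta_{(l,a)}\xi)(m)=\kappa^l\big(\tilde a^{q^\nu}\xi(\phi^lm)\big).$$
The trace from $A$ to $W[x]^\dagger$ identifies $S(M)^\vee$ with a module of row vectors of polynomials, on which $\Theta_{w'}\xi=\kappa^l(\xi F_{w'})$. Use the monomials $x^{u-(1,\dots,1)}$ as a basis. The matrix of $\Theta_{w'}$ is then the part of $\Theta$ with integral indices.

Let $\mathcal B$ be the span of the basis vectors with $u\in I_0$. By (6.1), it is stable under $\Theta_b$ and $\Theta_w$, and it contains the stable part $P_S$ of $\Theta_b$. Let $\mathrm{pr}_S$ be the projection to $P_S$.

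Restriction to the unit root part is a surjection
$$S(M)^\vee\longrightarrow S(M_0)^\vee=\mathrm{Hom}_{R[\Gamma]}(S(V),H\otimes_WR).\tag{6.2}$$
It commutes with all words, which act on the right side through $H$. The Frobenius map of $S(M)/S(M_0)$ is divisible by $\pi$. Thus every word of length at least $\nu/v(\pi)$ kills the kernel of (6.2). It follows that
$$P_S\cong\mathrm{Hom}_{R[\Gamma]}(S(V),P\otimes_WR).$$
The summand $\Lambda^h$ of $P$ gives the dual of $S(V)^h$. By Proposition 5.3, the map $\mathrm{pr}_S\Theta_w\mathrm{pr}_S$ has matrix $\alpha_S$ on this summand of $\mathcal B$, and it is zero on a complement. Both summands are free over $R/p^\nu$.

It remains to show that $\Theta_b^L=\mathrm{pr}_S$ on $\mathcal B$, for an $L$ independent of $S$. Let $Y$ be the matrix over $H\otimes R$ which expresses a basis of $V$ in terms of the basis of $M$. Since we are in the normalized case, we may assume that $Y\equiv\binom I0\pmod\pi$. The entries of $Y-\binom I0$ are then nilpotent, so they generate a finite $R$-algebra. This algebra contains the entries of every $S(Y)$.

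Consequently, there is one finite submodule $\mathcal C\subset H\otimes R$ such that (6.2) maps $\mathcal B$ into $\mathrm{Hom}(S(V),\mathcal C)$ for all $S$. Choose $L_0\geq\nu/v(\pi)$ such that $\Theta_b^{L_0}=\mathrm{pr}$ on $\mathcal C$ and on $P$. For $\xi\in\mathcal B$, the element $\Theta_b^{L_0}(\xi-\mathrm{pr}_S\xi)$ lies in the kernel of (6.2). It is therefore killed by $\Theta_b^{L_0}$. Every multiple $L$ of $2L_0$ has the required property. $\square$

*Proof of Theorem 1.4.* Let $w'=(l,a)$ be as in Lemma 6.3, and put $a'=a^{q^\nu}$. The fibre of $A$ at a Teichmüller point is a product over the points $y$ above it, and $t_{w'}$ takes the Teichmüller value of $a'(y)$ at $y$. The right side of Lemma 2.2(ii) is therefore
$$\sum_{y\in X(\mathbf F_{Q^m}),\ a'(y)\ne0}\chi_{a'}(y)\,\mathrm{Tr}\,S(\phi_y).$$
Thus $L(S(\phi)\otimes\chi_{a'},T)^{(-1)^{n-1}}$ differs from $\det(I-T\Theta)$ by a factor $\exp(\sum c_m(QT)^m/m)$ with integral $c_m$. Replacing $\phi$ by $\phi_0$ changes the L-function by a power series in $\pi^lT$ with integral coefficients and constant term $1$. For large $L$, both factors are analytic without zeros on $v(T)\geq-N$. Lemmas 6.2 and 6.3 give the required form of $\Theta$. The theorem holds with the function $a'$. $\square$

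## 7. The non-solvable case

Assume that the Lie algebra $\mathfrak g$ of $\Pi$ is not solvable. Consider its span over the maximal unramified extension of $\mathbf Q_p$, inside $\mathrm{End}(V\otimes\bar K)$. A Levi subalgebra of this span is non-zero. It is quasi-split by Steinberg's theorem [19, III.2.2–2.3], so it contains $\mathfrak{sl}_2$.

After enlarging $q$ and $K$, the $W[1/p]$-span of $\mathfrak g$ therefore contains a non-zero split semisimple Lie algebra $\mathfrak s$. If $\Pi$ contains an open subgroup of $\mathrm{SL}_r(\mathbf Z_p)$, we take $\mathfrak s=\mathfrak{sl}_r$. Define
$$e=\max_\mu\ \#\{\text{positive roots of $\mathfrak s$ not orthogonal to }\mu\},$$
where $\mu$ runs over the weights of $\mathfrak s$ in $V\otimes K$. Then $e\geq1$, and $e=r-1$ for $\mathfrak{sl}_r$.

Let $U_{\mathbf Z}$ be the Kostant form of the enveloping algebra of $\mathfrak s$. Replace $V$ by a lattice stable under $U_{\mathbf Z}$. Pass to a finite étale cover on which $\pi_1$ preserves $V$ and acts trivially on $V/p^2V$. By Lemma 2.1, we may assume that $(X,\phi,V)$ is normalized. These operations do not change $\mathfrak g$.

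For $\eta\in U_{\mathbf Z}$, let $n_\eta(S)$ be the number of non-zero eigenvalues of $\eta$ on $S(V)/\pi S(V)$, counted with multiplicity.

**Lemma 7.1.** *There are $\eta\in U_{\mathbf Z}$ and $j\ge1$ such that $\sum_i(-1)^{i-1}i\,n_\eta(S_{k,i})$ is a polynomial in $k$ of degree $e$ for $k\equiv1\pmod{p^j}$.*

*Proof.* Let $\Xi$ be the weight lattice and $\mathcal W$ the Weyl group. Choose $j$ so that the distinct weights of $V$ remain distinct modulo $p^j\Xi$. Let $\mathbf G$ be the simply connected group over $\mathbf F_p$ of the type of $\mathfrak s$. Its distribution algebra is $U_{\mathbf Z}\otimes\mathbf F_p$, and it acts on $S(V)/\pi S(V)$.

Let $E_\lambda$ run over the simple modules with $p^j$-restricted highest weight. By the theorems of Curtis and Steinberg [12, II.3], they are absolutely simple and pairwise non-isomorphic for the Frobenius kernel $\mathbf G_j$. Furthermore, every simple $\mathbf G$-module is uniquely the tensor product of some $E_\lambda$ and the $j$-th Frobenius twist of a simple module. Thus every invariant character is uniquely of the form
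$$\sum_\lambda\mathrm{ch}(E_\lambda)\,m_\lambda^{(j)},\qquad m_\lambda\in\mathbf C[\Xi]^{\mathcal W},\tag{7.1}$$
where the superscript multiplies all weights by $p^j$.

Choose a distribution on $\mathbf G_j$ which acts as $1$ on $E_\lambda$ and as $0$ on the other $E_{\lambda'}$. Lift it to $\eta_\lambda\in U_{\mathbf Z}$. On a module with character (7.1), it has $m_\lambda(1)\dim E_\lambda$ non-zero eigenvalues.

Let $\mathcal A$ be the quotient of $\mathbf C[\Xi]$ by the elements $m^{(j)}-m(1)$, with $m\in\mathbf C[\Xi]^{\mathcal W}$. Averaging over $\mathcal W$ and using (7.1), we see that the $\mathrm{ch}(E_\lambda)$ are linearly independent in $\mathcal A$. The numbers $m_\lambda(1)$ are the coordinates of (7.1) with respect to them. It suffices to show that the image in $\mathcal A$ of
$$\sum_i(-1)^{i-1}i\;\mathrm{ch}\,S_{k,i}(V)=\sum_\mu n_\mu\,[k\mu]$$
is a polynomial in $k$ of degree $e$. Here $n_\mu$ is the multiplicity of the weight $\mu$ in $V$.

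The points of $\mathcal A$ are the elements $\zeta$ of the complex torus with $\zeta^{p^j}=1$. Taylor expansion identifies the local factor at $\zeta$ with the coinvariant algebra of $\mathcal W$, and it sends $[\mu]$ to $\mu(\zeta)\exp(\mu)$. For $k\equiv1\pmod{p^j}$, our element has $\zeta$-component
$$\sum_{i\ge0}\frac{k^i}{i!}\sum_\mu n_\mu\,\mu(\zeta)\,\mu^i .$$
The functions $\zeta\mapsto\mu(\zeta)$ are linearly independent. Hence the coefficient of $k^i$ vanishes in $\mathcal A$ exactly when all the $\mu^i$ vanish.

By Borel's theorem, the coinvariant algebra is the cohomology ring of the flag variety. A Weyl conjugate of $\mu$ is the pull-back of an ample class on a partial flag variety. The dimension of that variety is the number of positive roots not orthogonal to $\mu$. Thus the degree in $k$ is $e$. $\square$

*Proof of Theorem 1.5.* Let $\eta$ be as in Lemma 7.1. On every $S(V)$, it acts as one fixed non-commutative polynomial over $W[1/p]$ in finitely many elements $\log\gamma$, with $\gamma\in\Pi$. We have $\gamma\equiv1\pmod{p^2}$ on every $S(V)$. The logarithmic series therefore converge uniformly in $S$. Truncating them and clearing denominators, we find $s\geq0$ and $\alpha\in W[\Pi]$ such that
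$$\alpha\equiv p^s\eta\pmod{p^{s+1}}\quad\text{on every }S(V).$$
Apply Theorem 1.4 with $N=s+1$. The matrix $p^{-s}\Theta_S$ is integral and is congruent to $\mathrm{diag}(\eta,0)$ modulo $p$. Its determinant converges on the closed unit disc and reduces to $\det(I-T\eta)$. Hence $\det(I-T\Theta_S)$ has exactly $n_\eta(S)$ reciprocal zeros of valuation $s$.

For $k\equiv1\pmod{Q-1}$, we have $(\phi_0\otimes\chi_a)^k=\phi_0^k\otimes\chi_a$. By (2.1), the degree function of $\phi\otimes\chi_a$ is
$$d_s(k)=(-1)^{n-1}\sum_i(-1)^{i-1}i\,n_\eta(S_{k,i}).$$
Lemma 7.1 gives the theorem with $m=p^j(Q-1)$. $\square$

## 8. Removing the character

Theorem 1.5 proves (c)$\Rightarrow$(a) in Theorem 1.1. The implication (b)$\Rightarrow$(c) is clear, and (a)$\Rightarrow$(b) was proved in section 4. The last assertion of Theorem 1.1 follows from the next result.

**Proposition 8.1.** *In Theorem 1.5, assume that the Frobenius polynomials of $\phi$ have coefficients in $\mathbf Q_p$. Then some untwisted pull-back of $\phi$ satisfies $\limsup|d_{s'}(k)|/k^e>0$ for some rational number $s'$.*

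*Proof.* Let $U/\mathbf F_Q$, $\chi=\chi_a$ and $s$ be given by Theorem 1.5. Let $\Delta(k)$ be the difference degree of $L(U,\phi_0^k\otimes\chi,T)$ at valuation $s$. The L-functions for the characters $\chi^{p^t}$ are Galois conjugate over $\mathbf Q_p$. They all have the same degree $\Delta(k)$.

Choose an integer $c>(p-1)s$. Let $Y\subset U\times\mathbf A^{c+1}$ be defined by
$$z_0^{Q-1}\prod_{i=1}^c(z_i^p-z_i)=a.$$
It is smooth and geometrically connected. For $0<i<Q-1$ and a non-trivial character $\psi$ of $\mathbf F_p$, put
$$g(i,\psi)=-\sum_{u\in\mathbf F_Q^\times}[u]^{-i}\psi(\mathrm{Tr}\,u),$$
where $[u]$ is the Teichmüller lifting. Counting the fibres of $Y\to U$ and using the Hasse–Davenport relation, we obtain
$$L(Y,\phi_0^k,T)=\prod_{t=0}^cL(U,\phi_0^k,Q^tT)^{\binom ct(-p)^{c-t}}\ \prod_{i,\psi_1,\dots,\psi_c}L\big(U,\phi_0^k\otimes\chi^i,\ g(i,\psi_1)\cdots g(i,\psi_c)T\big)^{(-1)^c}.$$
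By Stickelberger's theorem, $(p-1)\,v(g(i,\psi))$ is the sum of the $p$-adic digits of $i$.

Take $s'=s+c/(p-1)$. A factor with digit sum at least two has no reciprocal zero or pole of valuation less than $2c/(p-1)$, and this exceeds $s'$. There are $v(Q)$ values of $i$ with digit sum one. Therefore
$$d_{s'}(Y,k)-\sum_{t=0}^c\binom ct(-p)^{c-t}\,d_{s'-t\,v(Q)}(U,k)=(1-p)^c\,v(Q)\,\Delta(k).$$
On an arithmetic progression, the right side is a polynomial of degree $e$. One of the finitely many degree functions on the left must have the required growth. $\square$

*Proof of Corollary 1.2.* Take a geometric component of the ordinary locus of the Siegel modular variety, with full level at least three and prime to $p$. The first crystalline cohomology of the universal family is overconvergent [2], and its Frobenius polynomials have integer coefficients. Its unit root part has geometric monodromy group $\mathrm{GL}_g(\mathbf Z_p)$ [9, V.7]. Proposition 8.1 gives the lower bound for a pull-back of this family. Theorem 1.3 gives the upper bound. $\square$

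We close with the case that our method leaves open.

**Question 8.2.** *If $\Pi$ has no open solvable subgroup, is $D_s(k)$ unbounded for some $s$ already over $X$?*

## References

[1] J. C. Andrade, S. M. Gonek and Y. Lee, *Universality of L-functions over function fields*, arXiv:1809.00483.

[2] P. Berthelot, *Géométrie rigide et cohomologie des variétés algébriques de caractéristique p*, Mém. Soc. Math. France (N.S.) **23** (1986), 7–32.

[3] M. Boyarsky, *p-adic gamma functions and Dwork cohomology*, Trans. Amer. Math. Soc. **257** (1980), 359–369.

[4] R. Coleman, *p-adic Banach spaces and families of modular forms*, Invent. Math. **127** (1997), 417–479.

[5] R. Crew, *F-isocrystals and p-adic representations*, Proc. Sympos. Pure Math. **46**, Part 2 (1987), 111–138.

[6] M. D'Addezio, *Parabolicity conjecture of F-isocrystals*, Ann. Math. **198** (2023), 619–656.

[7] B. Dwork, *On the rationality of the zeta function of an algebraic variety*, Amer. J. Math. **82** (1960), 631–648.

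[8] B. Dwork, *Normalized period matrices* II, Ann. Math. **98** (1973), 1–57.

[9] G. Faltings and C.-L. Chai, *Degeneration of Abelian Varieties*, Springer, 1990.

[10] F. Gouvêa and B. Mazur, *Families of modular eigenforms*, Math. Comp. **58** (1992), 793–805.

[11] E. Grosse-Klönne, *On families of pure slope L-functions*, Doc. Math. **8** (2003), 1–42.

[12] J. C. Jantzen, *Representations of Algebraic Groups*, 2nd ed., Amer. Math. Soc., 2003.

[13] N. Katz, *Slope filtration of F-crystals*, Astérisque **63** (1979), 113–164.

[14] K. Kedlaya, *More étale covers of affine spaces in positive characteristic*, J. Algebraic Geom. **14** (2005), 187–192.

[15] K. Kedlaya, *Notes on isocrystals*, J. Number Theory **237** (2022), 353–394.

[16] D. Ruelle, *Zeta-functions for expanding maps and Anosov flows*, Invent. Math. **34** (1976), 231–242.

[17] J.-P. Serre, *Abelian ℓ-adic Representations and Elliptic Curves*, Benjamin, 1968.

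[18] J.-P. Serre, *Linear Representations of Finite Groups*, Springer, 1977.

[19] J.-P. Serre, *Galois Cohomology*, Springer, 1997.

[20] K. E. Smith, *The D-module structure of F-split rings*, Math. Res. Lett. **2** (1995), 377–386.

[21] D. Wan, *Dwork's conjecture on unit root zeta functions*, Ann. Math. **150** (1999), 867–927.

[22] D. Wan, *Higher rank case of Dwork's conjecture*, J. Amer. Math. Soc. **13** (2000), 807–852.

[23] D. Wan, *Rank one case of Dwork's conjecture*, J. Amer. Math. Soc. **13** (2000), 853–908.
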